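\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\tilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Klee}{\mbox{\sf Klee}}
\newcommand{\Depth}{\mbox{\sf Signed-Depth}}
\newcommand{\Disc}{\mbox{\sf Box-Discrepancy}}
\newcommand{\BS}{\mbox{\sf Box-Sum}}
\newcommand{\BBS}{\mbox{\sf Batched-Box-Sum}}
\newcommand{\LS}{\mbox{\sf Labeled-Sum}}
\newcommand{\arr}{\texorpdfstring{$\rightarrow$}{to}}

\title{Beating $n^{d/2}$ for Klee's Measure Problem in High Dimensions:\\ Fredman's Trick for Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klee's measure problem asks for the volume of the union of $n$ axis-parallel boxes in $\R^d$. Overmars and Yap [FOCS 1988] solved it in $O(n^{d/2}\log n)$ time. Later algorithms have saved only logarithmic factors, and it has been open whether the exponent $d/2$ can be lowered in any dimension.

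We show that it can. There is an absolute constant $\eps>0$ such that, for every fixed $d\ge 200$, the problem has a deterministic algorithm with running time $O(n^{(1/2-\eps)d})$. The proof has two parts.
\begin{itemize}
\item We reduce the problem to evaluating a few small multilinear forms at many points.
\item We superpose many evaluations of one form and pay for them once. The unwanted cross terms are removed by an algebraic version of Fredman's trick, similar to the way Chan, Vassilevska Williams and Xu [STOC 2022] use that trick.
\end{itemize}
The method also lowers the exponent $d/2$ for the maximum depth of a set of boxes ($d\ge 400$), and the exponent $d$ for the box discrepancy of a two-colored point set ($d\ge 200$). The constant $\eps$ is very small, and the low-dimensional cases remain open.
\end{abstract}

\section{Introduction}

Computing the volume of a union of $n$ axis-parallel boxes in $\R^d$, which we call \Klee, is one of the oldest problems in computational geometry. Klee~\cite{Kle77} posed it for intervals in 1977. Bentley~\cite{Ben77} solved the planar case in $O(n\log n)$ time, and van Leeuwen and Wood~\cite{vLW81} obtained $O(n^{d-1})$ time for $d\ge3$. In 1988, Overmars and Yap~\cite{OY91} reached $O(n^{d/2}\log n)$. Chan~\cite{Cha10,Cha13} removed the logarithm, and saved further logarithmic factors for several variants. Exponents near $d/3$ are known for special shapes, such as cubes and orthants~\cite{Bri12,Cha13}. For arbitrary boxes the exponent has stayed at $d/2$.

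Several conditional lower bounds have been offered as explanations.
\begin{itemize}
\item {\bf Cliques.} Chan~\cite{Cha10} reduced $d$-clique detection on $\sqrt n$ vertices to \Klee. This suggests that $d/2$ is the right exponent for ``combinatorial'' algorithms.
\item {\bf Weighted cliques.} Backurs, Dikkala and Tzamos~\cite{BDT16} derived the exponent $d/2$ for the related weighted depth problem, with large weights, from the hardness of maximum-weight clique.
\item {\bf Hypercliques.} K\"unnemann~\cite{Kun22} proved a tight bound for $d=3$ under the $3$-uniform hyperclique hypothesis. Gorbachev and K\"unnemann~\cite{GK23} asked whether a tight bound also holds for $d\ge4$, and reached the exponent $d/3+\Omega(\sqrt d)$.
\end{itemize}

Much of this evidence has recently disappeared. Alman and Vassilevska Williams~\cite{AV26} found a truly subcubic algorithm for all-pairs shortest paths, which also speeds up maximum-weight clique. The hyperclique hypothesis was then refuted by Fischer~\cite{Fis26} and by Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26}. But the reductions above go \emph{to} the geometric problems, so they do not turn these results into geometric algorithms. To our knowledge, the following question is still open.

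\begin{center}
\emph{Is there any dimension $d$ in which \Klee\ can be solved in $O(n^{d/2-\delta})$ time for some $\delta>0$?}
\end{center}

It is not obvious how matrix multiplication could help. The Overmars--Yap algorithm sums over about $(\sqrt n)^d$ cells, and the uncovered volume of a cell is a product of $d$ lengths. In a clique or hyperclique count, each factor ignores some of the summation indices. Here, each length depends on all $d$ of them.

\paragraph{Remarks on models of computation.}
We use the Real RAM without the floor function. Every real number computed by our algorithm for \Klee\ is a polynomial of degree at most $d$ in the input coordinates. For polynomially bounded integer coordinates, the arithmetic can be done modulo $O(1)$ primes of size $\Theta(n)$, so the same bound holds on a Word RAM with $O(\log n)$-bit words.

\subsection{Our results}

\subsubsection{Main result: a smaller exponent for Klee's measure problem}

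We answer the question positively in all but finitely many dimensions. The saving in the exponent grows linearly with $d$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps>0$ such that, for every fixed $d\ge200$, \Klee\ for $n$ boxes in $\R^d$ can be solved deterministically in $O(n^{(1/2-\eps)d})$ time.
\end{theorem}

In particular, the tight lower bound sought in~\cite{GK23} fails for every $d\ge200$.

\subsubsection{Other reductions}

In \Depth, we are given $n$ boxes with weights in $\{-1,+1\}$, and want the maximum, over all points, of the total weight of the boxes containing the point. With all weights $+1$, this is the usual maximum depth problem. In \Disc~\cite{DGM96}, we are given $n$ red and blue points, and want the largest difference between the numbers of red and blue points in an axis-parallel box.

\begin{theorem}\label{thm:depth}
There is an absolute constant $\eps>0$ for which the following deterministic time bounds hold for fixed $d$:
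\begin{itemize}
\item $O(n^{(1/2-\eps)d})$ for \Depth\ in $\R^d$, if $d\ge400$;
\item $O(n^{(1-2\eps)d})$ for \Disc\ in $\R^d$, if $d\ge200$.
\end{itemize}
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
Problem & Previous bound & New bound & Dimensions & Reference\\ \hline
\Klee & $n^{d/2}$ \cite{OY91,Cha13} & $n^{(1/2-\eps)d}$ & $d\ge200$ & Thm.~\ref{thm:main}\\ \hline
\Depth & $n^{d/2}$ \cite{Cha13} & $n^{(1/2-\eps)d}$ & $d\ge400$ & Thm.~\ref{thm:depth}\\ \hline
\Disc & $n^{d}$ \cite{BCNP14} & $n^{(1-2\eps)d}$ & $d\ge200$ & Thm.~\ref{thm:depth}\\ \hline
\end{tabular}
\caption{Running times, with logarithmic factors omitted from the previous bounds.}
\end{table}

\subsection{An Illustration of Our Techniques: Reduction from \LS\ to Matrix Multiplication}\label{sec:illus}

Our method resembles the approach of Chan, Vassilevska Williams and Xu~\cite{CVX22} to Fredman's trick~\cite{Fre76}. Suppose we want the smallest of $M$ sums $A[i,k]+B[k,j]$ for each of $n^2$ pairs $(i,j)$. A comparison between candidates $k$ and $k'$ has four terms. Fredman regroups them by side, into $A[i,k']-A[i,k]$ and $B[k,j]-B[k',j]$. Each side is a table of only $n$ numbers, so one can afford such tables for \emph{all pairs} of candidates. The number of comparisons drops from $Mn^2$ to $\OO(n^2+M^2n)$. This count leaves out a great deal of bookkeeping. The insight of~\cite{CVX22} is that the bookkeeping can be collected into large batches and passed to a subroutine, in their case one that finds triangles.

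Our plan is analogous, with products in place of differences. We superpose $M$ evaluations of a polynomial and visit each summand once instead of $M$ times. Each resulting cross term is regrouped by side, and becomes a bilinear form in two short tables. The bookkeeping now consists of linear maps, and the subroutine is rectangular matrix multiplication.

The idea of superposing cyclically shifted sums and subtracting cheaper cross terms is Pan's trilinear aggregation~\cite{Pan78}. We were also guided by the related cancellations of Solomonik and Demmel~\cite{SD21} and by the recent algorithms of~\cite{AV26,CIMY26}. The only algebraic result that we use as a black box is the following.

\begin{fact}[Lotti and Romani~\cite{LR83}]\label{fact:mm}
For every $\eta>0$ there is an integer $c$ such that an $N\times N$ matrix can be multiplied by an $N\times N^c$ matrix with $O(N^{c+1+\eta})$ arithmetic operations, using rational constants.
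\end{fact}

We fix $\eta=1/2000$ throughout. Thus a matrix with at most $N$ rows and columns can be applied to $P$ vectors in $O(PN^{1+\eta}+N^{O(1)})$ time.\footnote{We write $[m]=\{0,\dots,m-1\}$. Hidden constant factors, and the polylogarithmic factors hidden by $\OO$, may depend on the dimension. An $O(1)$ in an exponent is always an absolute constant.} Here is the intermediate problem to which we apply the plan.

\begin{problem}[\LS]
Let $a\ge8$ be even, let $a'\le a$ be a positive multiple of $6$, let $2\le2^\ell\le m$, and put $N=m^{a/2}$. For each \emph{axis} $i\in\{1,\dots,a\}$ there is a vector $x_i$ of $m$ variables. For $i\le a'$, each variable of $x_i$ has a \emph{label} in $\{0,1\}^\ell$, and each label is shared by $\OO(m/2^\ell)$ variables of $x_i$. We are given a polynomial
\[
T(x)=\sum_{u\in(\{0,1\}^\ell)^{a'}}\ \sum_{k\in[K]}\ \prod_{i=1}^a f_{i,u,k}(x_i),\qquad 2^{a'\ell}K=\OO(N),
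\]
where the $f_{i,u,k}$ are linear forms. For $i\le a'$, the form $f_{i,u,k}$ involves only variables with label $u_i$.

Given $P$ points, we want the sum of the values of $T$ at these points.
\end{problem}

If linear maps were free, there would be two ways to evaluate $T$ with $\OO(N)$ multiplications. We could go through the summands. Or we could list the $N$ monomials on each half of the axes and view $T$ as a bilinear form in the two lists. We use the first method for the superposition and the second for the cross terms.

\begin{lemma}\label{lem:overlay}
\LS\ can be solved in $\OO(PN^{1+\eta}/2^{a'\ell/48}+N^{O(1)})$ time.
\end{lemma}

\begin{proof}
Put axis $i$ in \emph{group} $i\bmod3$ and on \emph{side} $i\bmod2$. Each side has $a/2$ axes, and each group has at most $\lceil a/3\rceil$. For each group $g\in\Z_3$ and side $\sigma\in\Z_2$, exactly $a'/6$ labeled axes belong to both. Concatenating their labels, we view $u$ as six strings $u_{g,\sigma}$ of length $L=a'\ell/6$. For $c\in\{0,1\}^L$, define a permutation $\rho_c$ of these six-tuples by
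\[
\rho_c(s)_{g,\sigma}[p]=s_{g+c[p],\,\sigma}[p]\qquad(p\in[L]).
\]

Choose a code $\mathcal C\subseteq\{0,1\}^L$ with $M=2^{\lfloor L/8\rfloor}$ words and minimum Hamming distance at least $L/4$. A greedy search finds one in $N^{O(1)}$ time, since each chosen word excludes at most $\sum_{j<L/4}\binom Lj\le2^{0.82L}$ words. Divide the points into bundles of size $M$, padding the last bundle with zero points. Within a bundle, name the points $x^c$ for $c\in\mathcal C$. Let
\[
F_g^c(s,k)=\prod_{i\text{ in group }g}f_{i,\rho_c(s),k}(x_i^c),
\qquad
E_{c_0c_1c_2}=\sum_{s,k}F_0^{c_0}(s,k)\,F_1^{c_1}(s,k)\,F_2^{c_2}(s,k).
\]
Since $\rho_c$ is a permutation, $E_{ccc}=T(x^c)$. Therefore
\begin{equation}\label{eq:overlay}
\sum_{c\in\mathcal C}T(x^c)\ =\ \sum_{s,k}\ \prod_{g\in\Z_3}\Big(\sum_{c\in\mathcal C}F_g^c(s,k)\Big)\ -\sum_{\substack{c_0,c_1,c_2\in\mathcal C\\ \text{not all equal}}}E_{c_0c_1c_2}.
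\end{equation}

\emph{The superposition.} Fix $g$. For each $c$, list all products that take one entry from $x_i^c$ for every axis $i$ in group $g$. The combined list has length at most $Mm^{\lceil a/3\rceil}\le N$, because $M\le m^{a/48}$ and $a\ge8$. The $\OO(N)$ values $\sum_cF_g^c(s,k)$ are obtained by applying a matrix to this list. That matrix is the same for all bundles. Given these values for all three groups, the first term on the right of~(\ref{eq:overlay}) takes $\OO(N)$ more operations.

\emph{The cross terms.} Fix $c_0,c_1,c_2$, not all equal. Let $z$ be the number of positions $p$ at which the bits $c_0[p],c_1[p],c_2[p]$ are not all equal. At such a position there is a $g\in\Z_3$ with $c_g[p]=1$ and $c_{g+1}[p]=0$. Then, for every $s$ and both sides $\sigma$,
\begin{equation}\label{eq:collide}
\rho_{c_g}(s)_{g,\sigma}[p]\ =\ s_{g+1,\sigma}[p]\ =\ \rho_{c_{g+1}}(s)_{g+1,\sigma}[p].
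\end{equation}
A monomial of $E_{c_0c_1c_2}$ takes one variable from each axis, and an axis $i$ of group $g$ takes it from $x_i^{c_g}$. Regroup its variables by side. By~(\ref{eq:collide}), the $3L$ label bits on each side satisfy $z$ fixed equalities between disjoint pairs of bits. So the number of half-monomials that can occur on one side is at most
\[
2^{3L-z}\cdot\OO\big((m/2^\ell)^{a'/2}\big)\cdot m^{(a-a')/2}\ =\ \OO(N/2^z).
\]
Hence $E_{c_0c_1c_2}=v_0^{\top}Qv_1$, where $v_0,v_1$ list the values of these half-monomials. The matrix $Q$ depends on $c_0,c_1,c_2$, but not on the bundle.

The number $z$ is half the sum of the three pairwise distances of $c_0,c_1,c_2$. Thus $z\ge L/4$ for the at most $3M^2$ triples with two distinct words, and $z\ge3L/8$ for the at most $M^3$ triples with three distinct words. The lists for all cross terms together have length
\[
\OO(N)\cdot\big(3M^22^{-L/4}+M^32^{-3L/8}\big)=\OO(N).
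\]

\emph{Running time.} There are $N^{O(1)}$ matrices, and we compute them once in $N^{O(1)}$ time by expanding the definitions. Their dimensions add up to $\OO(N)$. We apply each matrix to all $\lceil P/M\rceil$ bundles together, using Fact~\ref{fact:mm}. The total time is $\OO((P/M)N^{1+\eta}+N^{O(1)})$, and $M\ge2^{a'\ell/48}/2$.
\end{proof}

\subsection{Paper Organization}

Section~\ref{sec:prelim} restates \Klee\ as the evaluation of a multilinear form and describes a space partition. Section~\ref{sec:batch} uses Lemma~\ref{lem:overlay} to handle one such form at many points. Section~\ref{sec:single} creates these batches from a single instance and proves Theorem~\ref{thm:main}. Section~\ref{sec:other} proves Theorem~\ref{thm:depth}, and Section~\ref{sec:final} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Box Forms}

Consider at most $m$ boxes in $[0,m)^a$, each a product of half-open intervals with integer endpoints. Suppose that, on every axis, each of $1,\dots,m-1$ is an endpoint of at most one box. Give each box $B$ a weight $w_B$. The resulting \emph{box form}, of \emph{size} $m$ and \emph{dimension} $a$, is
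\[
T(x_1,\dots,x_a)=\sum_{t\in[m]^a}\Big(\prod_{B\ni t}w_B\Big)\prod_{i=1}^a x_i[t_i].
\]
We can pad a box form to any size $m'>m$: move all endpoints equal to $m$ to $m'$, and set the new variables to zero.

\begin{problem}[\BS]
Evaluate a given box form at a given point.
\end{problem}

\begin{problem}[\BBS]
Compute the sum of the values of a given box form at $P$ given points.
\end{problem}

\begin{lemma}\label{lem:rank}
\Klee\ for $n$ boxes in $\R^d$ reduces in $O(n\log n)$ time to one instance of \BS\ of size $2n+1$ and dimension $d$.
\end{lemma}

\begin{proof}
On each axis, sort the $2n$ endpoints, putting left endpoints first in case of ties. Replace them by their ranks $1,\dots,2n$. For $1\le t<2n$, let $x_i[t]$ be the distance between the endpoints of ranks $t$ and $t+1$ on axis $i$. Let $x_i[0]=x_i[2n]=0$. With all weights equal to $0$, the value $T(x)$ is the uncovered volume of the bounding box of the input.
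\end{proof}

\subsection{A Space Partition}\label{sec:partition}

We use the partition of Overmars and Yap~\cite{OY91}, with adjustable integer parameters $h\le m$ and $b_1,\dots,b_a$. A box \emph{splits} an interval $I$ of axis $i$ if one of its endpoints on that axis lies strictly inside $I$. Otherwise, its $i$-th interval either contains $I$ or is disjoint from $I$. In the first case we say that the box \emph{spans} $I$.

We construct \emph{prefixes} $(I_1,\dots,I_j)$, where $I_i$ is an interval of axis $i$, starting from the empty prefix. A prefix \emph{marks} the boxes that split at least one of its intervals. To extend $(I_1,\dots,I_{j-1})$, we cut axis $j$ in two ways.
\begin{enumerate}
\item Cut at all multiples of $h$. The intervals between these cuts are the \emph{slabs} of axis $j$.
\item Sort the endpoints of marked boxes on axis $j$, ignoring $0$ and $m$. Make a \emph{secondary cut} at every $b_j$-th one.
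\end{enumerate}
Every resulting piece $I_j$ gives an extension. The prefixes of length $a$, viewed as products of intervals, are the \emph{cells}. They partition $[0,m)^a$. Fewer than $h$ boxes split any one slab, so we have:
\begin{enumerate}
\item[(P1)] A prefix of length $j-1$ marks at most $ah$ boxes and has $O(m/h+h/b_j)$ extensions.
\item[(P2)] Fewer than $b_j$ of the boxes marked by $(I_1,\dots,I_{j-1})$ split $I_j$.
\end{enumerate}

A box is \emph{complex} for a cell if it splits at least two of the cell's intervals. Any other box is \emph{assigned} to the axis whose interval it splits, or to the last axis if there is none. Inside the cell, membership in a box assigned to axis $i$ depends only on the $i$-th coordinate.

\section{Evaluating a Box Form at Many Points}\label{sec:batch}

Fix a box form $T$ of size $m$ and even dimension $a\ge180$. By padding, assume that $m$ is a power of $256$. Put
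\[
D=\sqrt m,\qquad \tau=D^{1/4},\qquad N=D^a,\qquad \kappa=\lceil a/15\rceil.
\]
Build the partition with $h=D$ and all $b_j=1$. Each axis has $D$ slabs. By (P1), each prefix has $O(D)$ extensions. By (P2), no box is complex. Therefore
\begin{equation}\label{eq:cells}
T(x)=\sum_{\text{cells }\gamma}\ \prod_{i=1}^a f_{i,\gamma}(x_i),
\end{equation}
where $f_{i,\gamma}$ is a linear form in the $D$ variables of the slab that contains the $i$-th interval of $\gamma$. All these forms can be computed in $N^{O(1)}$ time.

This is close to an instance of \LS\ with slabs as labels. The obstacle is that a single tuple of slabs may contain very many cells. As in~\cite{CVX22}, we separate a ``high'' case from a ``low'' case.

A slab of axis $j$ is \emph{crowded} for a prefix of length $j-1$ if more than $2a\tau$ secondary cuts lie strictly inside it. Two slabs on different axes form a \emph{heavy pair} if more than $\tau$ boxes split both. A slab is split by fewer than $D$ boxes, and each of them splits at most two slabs of another axis. Thus
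\begin{equation}\label{eq:heavy}
\text{a slab forms heavy pairs with at most $2D/\tau$ slabs of any other axis.}
\end{equation}

Consider a cell $(I_1,\dots,I_a)$ with slabs $v_1,\dots,v_a$. Suppose $v_j$ is crowded for $(I_1,\dots,I_{j-1})$. Then more than $a\tau$ marked boxes split $v_j$, and each also splits some $v_i$ with $i<j$. So $(v_i,v_j)$ is heavy for some $i<j$. Make the smallest such $i$ the \emph{parent} of $j$. If $v_j$ is not crowded, make $j$ a root. This defines a forest on the axes, which we call the \emph{type} of the cell.

The number of types depends only on $a$. For a type $\Phi$, let $T_\Phi$ be the part of~(\ref{eq:cells}) that comes from cells of that type.

\subsection{Types with Many Edges \arr\ Matrix Multiplication}

\begin{lemma}\label{lem:high}
If $\Phi$ has at least $3\kappa$ edges, then $T_\Phi$ can be evaluated at $P$ points in $O(PN^{1+\eta}/D^{\kappa/4-1}+N^{O(1)})$ time.
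\end{lemma}

\begin{proof}
We first find subforests $\Phi_0,\Phi_1$ that have $\kappa$ edges each and share at most one vertex. Join all roots to a new vertex by edges that we do not count. Take a deepest vertex $v$ whose subtree has at least $\kappa$ edges. Each branch below $v$, including its edge to $v$, has at most $\kappa$ edges. Collect branches until they have at least $\kappa$ edges in total. They then have fewer than $2\kappa$ edges, and meet the remaining edges only at $v$. Discard surplus edges and isolated vertices from both parts.

Each $\Phi_\sigma$ has at most $2\kappa\le a/2$ vertices. So we can divide the axes into two sides of size $a/2$ such that side $\sigma$ contains all but at most one vertex of $\Phi_\sigma$.

Consider the at most $a/2+1$ axes that lie on side $\sigma$ or in $\Phi_\sigma$. To count the tuples of slabs that a cell of type $\Phi$ can have on these axes, choose the slabs in increasing order of axis. By~(\ref{eq:heavy}), each of the $\kappa$ children in $\Phi_\sigma$ has at most $2D/\tau$ choices. Every other axis has at most $D$ choices. Once the slabs are fixed, there are $D^{a/2}$ ways to choose one variable from each axis of the side.

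Hence $O(D^{a+1}/\tau^\kappa)=O(N/D^{\kappa/4-1})$ half-monomials occur on each side, and $T_\Phi$ is a bilinear form in two lists of this length. We compute its matrix in $N^{O(1)}$ time and apply Fact~\ref{fact:mm}.
\end{proof}

\subsection{Types with Few Edges \arr\ \LS}

\begin{lemma}\label{lem:low}
If $\Phi$ has fewer than $3\kappa$ edges, then $T_\Phi$ can be written in $N^{O(1)}$ time as the polynomial of a \LS\ instance with $a'\ge4a/5-7$ and $2^\ell=D^{3/4}$.
\end{lemma}

\begin{proof}
The forest has at least $a-3\kappa+1\ge4a/5-2$ roots. Choose $a'\ge4a/5-7$ of them to be the labeled axes, with $a'$ divisible by $6$. Let $r=D/\tau=2^\ell$, and identify $[r]$ with $\{0,1\}^\ell$.

For each labeled axis $j$, we construct a map $\varphi_j$ from its slabs to $[r]$ with two properties.
\begin{enumerate}
\item[(i)] Each label is given to $O(\tau\log D)$ slabs.
\item[(ii)] For each prefix of length $j-1$ and each label, the uncrowded slabs with that label contain $O(\tau\log D)$ extensions of the prefix.
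\end{enumerate}
For (i), give every slab weight $1/\tau$. For (ii) and a fixed prefix, give crowded slabs weight $0$, and give each uncrowded slab its number of pieces divided by $2a\tau+1$. We obtain $O(N)$ weight functions $\theta$ with values in $[0,1]$, each of total weight $O(r)$. Consider
\[
\Psi=\sum_{\theta}\ \sum_{y\in[r]}\ \prod_{v:\,\varphi_j(v)=y}(1+\theta(v)).
\]
For a uniformly random $\varphi_j$, each product has expectation $\prod_v(1+\theta(v)/r)=O(1)$. By the method of conditional expectations, we find a map with $\Psi=O(Nr)$ in $N^{O(1)}$ time. Since $1+t\ge2^t$ for $t\in[0,1]$, every label has total weight at most $\log_2\Psi=O(\log D)$ under every $\theta$. This gives (i) and (ii).

Label each variable of $x_j$ by the label of its slab. By (i), a label is shared by $\OO(D\tau)=\OO(m/2^\ell)$ variables. Now name each cell of type $\Phi$ by going through its axes in order.
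\begin{itemize}
\item On a labeled axis $j$, the interval $I_j$ lies in an uncrowded slab. Record the label $u_j$ of this slab, and the rank of $I_j$ among the extensions counted in (ii).
\item On any other axis, record the rank of $I_j$ among the $O(D)$ extensions of the preceding prefix.
\end{itemize}
Let $k$ be the tuple of recorded ranks. The name $(u,k)$ determines $I_1,\dots,I_a$ one after another, so distinct cells have distinct names. The number of possible tuples $k$ is $K=\OO(\tau^{a'}D^{a-a'})$, and thus $2^{a'\ell}K=\OO(N)$.

Set $f_{i,u,k}=f_{i,\gamma}$ if $(u,k)$ names the cell $\gamma$, and $f_{i,u,k}=0$ if it names no cell. On a labeled axis $i$, this form involves only variables with label $u_i$. Finally, renumber the axes so that the labeled ones come first.
\end{proof}

\begin{theorem}\label{thm:batch}
There is an absolute constant $C\ge1$ such that, for every fixed even $a\ge180$, \BBS\ of size $m$ and dimension $a$ can be solved in $O(Pm^{a/2-a/190}+m^{Ca})$ time.
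\end{theorem}

\begin{proof}
We treat each type separately, and compare the cost per point with $N^{1+\eta}$. For a type with many edges, Lemma~\ref{lem:high} saves a factor of
\[
D^{\kappa/4-1}\ge D^{a/60-1}\ge D^{a/90}.
\]
For a type with few edges, Lemmas~\ref{lem:low} and~\ref{lem:overlay} save a factor of
\[
2^{a'\ell/48}=D^{a'/64}\ge D^{a/80-7/64}\ge D^{a/90}.
\]
The total time is therefore $\OO(PD^{a+a/2000-a/90}+N^{O(1)})$. The claim follows from $1/90-1/2000>1/95$ and $D=\sqrt m$.
\end{proof}

\section{Evaluating a Box Form at One Point}\label{sec:single}

Theorem~\ref{thm:batch} helps only when one form is needed at many points. Different cells of a partition usually have different complex boxes, and so give different forms. To create repetition, we set aside a few axes and cut them more finely. This increases the number of cells, but by less than Theorem~\ref{thm:batch} saves.

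\subsection{\BS\ \arr\ \BBS}

\begin{lemma}\label{lem:reduce}
Let $d=a+\beta$ with $a,\beta\ge1$, let $b\le n$ be a positive integer, and put $P=(n/b)^{a/2}(nb)^{\beta/2}$. Then \BS\ of size $n$ and dimension $d$ reduces in $\OO(bP)$ time to adding up the answers of $O((n/b)^{a/2}b^\beta)$ instances of \BBS. These instances have size $O(b)$, dimension $a$, and $O(P)$ points in total. The reduction works over any commutative semiring.
\end{lemma}

\begin{proof}
Build the partition of $[0,n)^d$ with $h=\lceil\sqrt{nb}\,\rceil$, with $b_j=b$ for $j\le a$, and with $b_j=1$ for $j>a$. By (P1), a prefix has $O(\sqrt{n/b})$ extensions on each of the first $a$ axes, and $O(\sqrt{nb})$ on each of the others. So there are $O(P)$ cells.

\emph{The forms.} Consider a cell $(I_1,\dots,I_d)$. If a box splits $I_i$ and $I_j$ with $i<j$, then $j\le a$ by (P2). Thus the set of complex boxes depends only on $\pi=(I_1,\dots,I_a)$, and no complex box splits any of $I_{a+1},\dots,I_d$. Again by (P2), there are fewer than $ab$ complex boxes. For each $i\le a$, their endpoints cut $I_i$ into at most $m=2ab+1$ subintervals, which we call \emph{runs}.

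Let $S$ be the set of complex boxes that intersect the cell. Each of them spans $I_{a+1},\dots,I_d$. Project these boxes to the first $a$ axes, clip them to $\pi$, and contract every run to a single position. After padding, this gives a box form $T_{\pi,S}$ of size $m$ and dimension $a$.

For fixed $\pi$, the set $S$ is determined by the positions of $I_{a+1},\dots,I_d$ among the endpoints of the complex boxes. There are $O(b^\beta)$ possibilities. So only $O((n/b)^{a/2}b^\beta)$ forms arise.

\emph{The points.} Call a box \emph{present} on axis $i$ if it is assigned to that axis and spans the cell's other $d-1$ intervals. For an interval $J\subseteq I_i$, define
\[
W_i(J)=\sum_{t\in J\cap\Z}x_i[t]\prod_B w_B,
\]
where $B$ ranges over the boxes present on axis $i$ whose $i$-th interval contains $t$. For $i\le a$, let $y_i$ be the vector of values of $W_i$ on the runs of $I_i$, padded with zeros. By distributivity, the cell contributes
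\[
T_{\pi,S}(y_1,\dots,y_a)\cdot\prod_{j>a}W_j(I_j)
\]
to the answer. We absorb the last product into $y_1$. Each cell thus supplies one point to the instance for $T_{\pi,S}$.

\emph{Computing the points.} As in~\cite{OY91}, we keep the present boxes of each axis in a segment tree. Each box is stored at the $O(\log n)$ dyadic intervals that make up its interval on that axis. A node maintains the product of its stored weights in a balanced tree. Its value is this product times the sum of its children's values, or times $x_i[t]$ at leaf $t$. Inserting a box, deleting a box, and computing $W_i(J)$ each take $\OO(1)$ time and use only addition and multiplication.

We visit the cells in lexicographic order. Fix $(I_1,\dots,I_{d-2})$. In $\OO(n)$ time we find its marked boxes and initialize the trees. There are two kinds of updates.
\begin{itemize}
\item A box is present on axis $d$ exactly when it spans $I_1,\dots,I_{d-1}$. This holds for a consecutive sequence of choices of $I_{d-1}$. So these updates cost $\OO(n)$ in total for the fixed prefix.
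\item A box that is complex, or is present on another axis, is one of the $O(h)$ boxes marked by $(I_1,\dots,I_{d-1})$. We list these boxes from the sorted endpoints. They do not split $I_d$, so their assignment does not depend on $I_d$. Each spans a consecutive sequence of choices of $I_d$. So these updates cost $\OO(h)$ for each $I_{d-1}$.
\end{itemize}
At each cell, we spend $\OO(b)$ time to make the queries, find $S$, and add the point to its instance. There are $O(P/n)$ prefixes of length at most $d-2$, and $O(P/h)$ of length $d-1$. The total time is $\OO(bP)$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:rank}, it suffices to solve \BS\ of size $n$ and dimension $d$. Let $b=\lceil n^{1/(2400C)}\rceil$, with $C$ from Theorem~\ref{thm:batch}. For any even $a\ge180$ and $\beta=d-a\ge1$, Lemma~\ref{lem:reduce} and Theorem~\ref{thm:batch} give the time bound
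\begin{equation}\label{eq:total}
\OO(bP)+O\big(Pb^{a/2-a/190}+(n/b)^{a/2}b^{\beta+Ca}\big)
\ =\ O\big(n^{d/2}\,b^{\beta/2-a/190}+n^{a/2}\,b^{Cd-1}\big).
\end{equation}
Choose $\beta\in\{\lfloor d/100\rfloor-1,\lfloor d/100\rfloor\}$ so that $a=d-\beta$ is even. Since $d\ge200$, we have $d/300\le\beta\le d/100$ and $a\ge0.99d\ge198$. It follows that
\[
\frac a{190}-\frac\beta2\ \ge\ \Big(\frac{0.99}{190}-\frac1{200}\Big)d\ \ge\ \frac d{5000}.
\]
So the first term on the right of~(\ref{eq:total}) is $O(n^{d/2}b^{-d/5000})$. The second is $O(n^{d/2-d/600+d/2400})$. Both are $O(n^{(1/2-\eps)d})$ for $\eps=1/(1.2\cdot10^7\,C)$.
\end{proof}

\section{Other Reductions}\label{sec:other}

\subsection{\Depth\ \arr\ \BBS}

Lemma~\ref{lem:overlay} uses subtraction, so it does not apply directly to a maximum. We encode depths as exponents. Only a range of $O(b)$ exponents turns out to matter.

\begin{lemma}\label{lem:depth}
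With $\eps$ as above and any fixed $d\ge400$, \Depth\ in $\R^d$ can be solved in $O(n^{(1/2-\eps)d})$ time.
\end{lemma}

\begin{proof}
We take the input boxes to be closed, and pass to ranks as in Lemma~\ref{lem:rank}. A real coordinate $\xi$ corresponds to the position that counts the left endpoints $\le\xi$ and the right endpoints $<\xi$. Set $x_i[t]=0$ if position $t$ arises in this way on axis $i$, and $x_i[t]=-\infty$ otherwise. The answer is the value of the resulting box form over the $(\max,+)$ semiring.

Apply Lemma~\ref{lem:reduce}, with $b$ as in the proof of Theorem~\ref{thm:main}. We obtain forms of size $m=O(b)$ and points $y$. The answer is the maximum, over these points and all $t\in[m]^a$, of
\[
\sum_{i=1}^a y_i[t_i]+\sum_{B\ni t}w_B,
\]
where $B$ ranges over the boxes of the form to which $y$ belongs. The second sum lies in $[-m,m]$.

Let $\mu(y)=\sum_i\max y_i$, and let $\mu^*$ be the largest $\mu(y)$. The answer is at least $\mu^*-m$, so an optimal pair $(y,t)$ has $\sum_iy_i[t_i]\ge\mu^*-2m$. We may therefore discard every point with $\mu(y)<\mu^*-2m$, and every entry of $y_i$ that is smaller than $\max y_i-2m$.

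Let $Z$ be an indeterminate. Replace discarded entries by $0$, and every other entry $y_i[t]$ by $Z^{y_i[t]-\max y_i}$. Multiply the first vector of each point by $Z^{\mu(y)-\mu^*}$, and replace each weight $w_B$ by $Z^{w_B}$. With ordinary addition and multiplication, the answers of all the instances now add up to a Laurent polynomial in $Z$. Its exponents have absolute value $O(b)$. Its coefficients are nonnegative integers, at most $(2n+1)^d$. Its degree plus $\mu^*$ is the desired maximum.

We recover this polynomial by interpolation from $O(b)$ values of $Z$, modulo each of $d+1$ primes of size $\Theta(n)$. This multiplies the bound~(\ref{eq:total}) by $O(b)$, giving
\[
O\big(n^{d/2}\,b^{1+\beta/2-a/190}+n^{a/2}\,b^{Cd}\big).
\]
Choose $\beta\in\{\lfloor d/200\rfloor-1,\lfloor d/200\rfloor\}$ so that $a=d-\beta$ is even. Since $d\ge400$, we have $d/600\le\beta\le d/200$ and
\[
\frac a{190}-\frac\beta2-1\ \ge\ \Big(\frac{0.995}{190}-\frac1{400}-\frac1{400}\Big)d\ \ge\ \frac d{5000}.
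\]
The time is thus $O(n^{d/2}b^{-d/5000}+n^{d/2-d/1200+d/2400})=O(n^{(1/2-\eps)d})$.
\end{proof}

\subsection{\Disc\ \arr\ \Depth}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
The first claim is Lemma~\ref{lem:depth}. For the second, we use the standard mapping of a box $\prod_i[l_i,r_i]$ to the point $(l,r)\in\R^{2d}$ (see~\cite{BCNP14}). The box contains an input point $p$ exactly when $(l,r)$ lies in the orthant given by $l_i\le p_i\le r_i$ for all $i$. A pair with some $l_i>r_i$ lies in no such orthant and represents an empty box.

Clip the orthants to a large box. Give red points weight $+1$ and blue points weight $-1$, and apply Lemma~\ref{lem:depth} in dimension $2d$. Repeat with the signs exchanged, and return the larger answer.
\end{proof}

\section{Miscellaneous Remarks}\label{sec:final}

We have not optimized the thresholds $200$ and $400$. They do not depend on the constant $c$ in Fact~\ref{fact:mm}. The value of $\eps$ does, and it is far too small for the algorithm to be practical.

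Our results leave the dimensions $3\le d<200$ open. The case $d=3$ seems to need a further idea. With three axes, one side of a cross term holds two axes and has $D^4$ monomials. Even identical labels on these two axes reduce this only to $D^3$, which is the number of cells we started with.

Lemma~\ref{lem:depth} relies on the weights being small. It would be interesting to beat $n^{d/2}$ for weighted depth with arbitrary real weights, now that the lower bound of~\cite{BDT16} no longer stands in the way.

\end{document}
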